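\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Properly Embedded $H$-Planes in $\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$ and $H>0$, we construct complete hypersurfaces of
constant mean curvature $H$ that are properly embedded in $\R^{n+1}$ and
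diffeomorphic to $\R^n$. By a theorem of Meeks, there is no such surface
in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

Meeks~\cite{Me} proved in 1988 that a properly embedded surface in $\R^3$
with non-zero constant mean curvature and finite topology cannot have
exactly one end. In particular, it is never diffeomorphic to a plane.
Building on this work, Korevaar, Kusner and Solomon~\cite{KKS} showed that
each end of such a surface converges to a Delaunay surface. Meeks and
Tinaglia~\cite{MT1} later removed the hypothesis of properness. They proved
that a compact embedded disk of constant mean curvature $H>0$ has intrinsic
radius at most $C/H$, and that its curvature is bounded a priori away from
its boundary.

In higher dimensions, the cylinders $\Sph^k\times\R^{n-k}$ show that having
one end, or being simply-connected, is no longer an obstruction. The
question that remains is whether $\R^n$ itself has a complete embedding in
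$\R^{n+1}$ with constant mean curvature $H>0$. We call the image of such an
embedding an \emph{$H$-plane}; here $H$ is the average of the principal
curvatures. Products of surfaces with Euclidean spaces, the embedded
equivariant examples of Hsiang~\cite{Hs} and the gluing constructions of
Breiner and Kapouleas~\cite{BK} all have non-trivial homology. As far as we
know, the question has been open for every $n\geq3$. The next theorem
answers it in all of these dimensions.

\begin{theorem}\label{main}
For every $n\geq3$ and $H>0$ there is a complete, properly embedded
hypersurface $\Sigma_H\subset\R^{n+1}$ of constant mean curvature $H$ that
is diffeomorphic to $\R^n$ and has the following properties:
\begin{enumerate}
\item $\Sigma_H$ is invariant under a one-parameter group of screw motions
about a subspace $L$ of codimension two. Each orbit of the group of
rotations about $L$ meets $\Sigma_H$ in at most two points.
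\item $\Sigma_H$ lies within distance $1/H$ of one half of a helicoid in
$\R^3\times\{0\}$. In particular, it is contained in a slab.
\item The second fundamental form $A$ of $\Sigma_H$ is bounded. For fixed
$n$ and $H$, the example can be chosen with $\sup|A|$ arbitrarily large.
\end{enumerate}
\end{theorem}

Thus, for $n\geq2$, the space $\R^{n+1}$ contains an $H$-plane if and only
if $n\geq3$. It also follows that the radius and curvature estimates
of~\cite{MT1}, and the one-sided curvature estimate of~\cite{MT2}, fail in
every higher dimension. By an \emph{$H$-disk} we mean an embedded closed
$n$-ball of constant mean curvature $H$.

\begin{corollary}\label{cor}
Let $n\geq3$ and $\varepsilon>0$.
\begin{enumerate}
\item Some $1$-disk in $\R^{n+1}$ has a point at intrinsic distance more
than $1/\varepsilon$ from its boundary at which $|A|>1/\varepsilon$.
\item For some $H>0$ there is an $H$-disk in $\{x_{n+1}>0\}$, with boundary
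outside the unit ball, that has a point $p$ with $|p|<\varepsilon$ and
$|A|(p)>1/\varepsilon$.
\end{enumerate}
\end{corollary}

Our starting point is an idea that Coskunuzer, Meeks and
Tinaglia~\cite{CMT} used to construct non-proper planes of constant mean
curvature in $\mathbb H^2\times\R$. They unwind rotationally invariant
examples with fundamental group $\mathbb Z$ by passing to the universal
cover of a region that surrounds the axis. In that cover they find a
solution that is disjoint from its images under the deck group, so that it
projects to an embedded, spiraling plane. We apply this idea to a
rotationally invariant $\Sph^1\times\R^{n-1}$ from the class studied by
Hsiang~\cite{Hs}. The planes in~\cite{CMT} are stable and come from Plateau
problems. That route is closed here, since a properly embedded $H$-plane in
$\R^{n+1}$ has infinite index by a theorem of Niu~\cite{Ni}. We use a fixed
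point argument instead.

The cross-section of $\Sigma_H$ begins like a string of round spheres
joined by small necks, and it has only one end. Butscher and
Mazzeo~\cite{BM} constructed one-ended strings in certain Riemannian
manifolds, where the gradient of the scalar curvature balances the pull of
the necks. In our examples this role is played by the curvature of the
helices along which the spheres move. We measure the balance with the flux
of~\cite{KKS}. The treatment of the lowest Fourier mode by an ordinary
differential equation, and of the higher modes by the maximum principle, is
in the spirit of Mazzeo and Pacard~\cite{MP}.

For minimal hypersurfaces, the extension of the three-dimensional theory
has been taken up recently. Aryan and McWeeney~\cite{AM1} found complete,
embedded, non-proper examples of infinite topology for all $n\geq3$.
Half-space and properness theorems in $\R^4$, under additional hypotheses,
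appear in~\cite{AM2,AMT}. For $H>0$, the corresponding properness problem
is not decided by Theorem~\ref{main}.

\begin{question}
Is every $H$-plane in $\R^{n+1}$, $n\geq3$, properly embedded?
\end{question}

\section{Preliminaries}\label{prelim}

Throughout, $q=n-2\geq1$. After a dilation, it is enough to construct
examples whose principal curvatures have sum $q+1$, that is, $H=(n-1)/n$.

The construction involves two parameters, $\kappa\geq1$ and $r_0$. The
phrase ``$r_0$ is large'' means large in terms of $n$ and $\kappa$. The
positive constants $C,C_1,C_2,\delta$ depend only on $n$.

\subsection{Hypersurfaces invariant under screw motions}

Write $\R^{n+1}=\C\times\R\times\R^q$ and $L=\{0\}\times\R\times\R^q$. We
describe the universal cover of $\R^{n+1}-L$ by
\[
\Pi\colon\wt\Omega=(0,\infty)\times\R\times\R\times\R^q\to\R^{n+1}-L,\qquad
\Pi(r,\theta,z,y)=(re^{i\theta},z+\theta,y).
\]
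Translations in $\theta$ project to screw motions. The deck group is
generated by $(\theta,z)\mapsto(\theta+2\pi,z-2\pi)$, and so
\begin{equation}\label{inj}
\Pi\text{ is injective on }\{|z|<\pi\}.
\end{equation}

We replace $z$ by $x_0=rz/\sqrt{1+r^2}$ and put $x=(x_0,y)\in\R^{q+1}$. A
hypersurface of $\wt\Omega$ that is invariant under translations in
$\theta$ has the form $S\times\R$, where the \emph{cross-section} $S$ is a
hypersurface of the half-space $\{(r,x)\mid r>0\}$.

The metric of $\wt\Omega$ is $dr^2+r^2d\theta^2+(dz+d\theta)^2+|dy|^2$. Its
volume form is $r\,dr\,d\theta\,dz\,dy$, and a function $F(r,z,y)$ has
$|dF|^2=F_r^2+(1+r^{-2})F_z^2+|\nabla_yF|^2$. In the coordinates $(r,x)$,
the field $\sqrt{1+r^{-2}}\,\partial_z$ becomes $\partial_{x_0}$, and
differentiation in $r$ at fixed $(z,y)$ becomes
\[
D=\partial_r+\beta(r)\,x_0\,\partial_{x_0},\qquad
\beta(r)=\frac1{r(1+r^2)}.
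\]
Hence, if $S=\{F=0\}$, the sum of the principal curvatures of $S\times\R$ is
\begin{equation}\label{h}
h=D\Big(\frac{DF}W\Big)+\frac1r\,\frac{DF}W
+\Div_x\Big(\frac{\nabla_xF}W\Big),\qquad W^2=(DF)^2+|\nabla_xF|^2 .
\end{equation}
Let $h_0$ denote the same expression with $\beta$ replaced by $0$. It is
the sum of the principal curvatures of the rotationally invariant
hypersurface $\{(re^{i\theta},x)\mid(r,x)\in S\}$. Thus unwinding changes
the coefficients of the equation only by $O(r^{-3})$ when $x$ is bounded.

\subsection{Rotationally invariant hypersurfaces}

Consider a cross-section
\[
Y(t,\omega)=(r(t),\rho(t)\omega),\qquad\omega\in\Sph^q,
\]
with $r_t=\rho\cos\alpha$ and $\rho_t=\rho\sin\alpha$, where
$|\alpha|<\pi/2$. We call $(r,\rho,\alpha)$ the \emph{profile} and write
\[
c=\cos\alpha,\qquad s=\sin\alpha,\qquad\sigma=\rho/c,\qquad\mu=\alpha_t/c .
\]
We orient $Y$ by its Euclidean unit normal $N=(-s,c\,\omega)$, and nearby
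hypersurfaces by continuity. The associated rotationally invariant
hypersurface has principal curvatures $c/\rho$ (with multiplicity $q$),
$-\alpha_t/\rho$ and $-s/r$. Therefore $h_0=q+1$ is the case $g=0$ of the
system
\begin{equation}\label{ode}
r_t=\rho c,\qquad\rho_t=\rho s,\qquad
\alpha_t=qc-(q+1)\rho-\frac{\rho s}r+\frac{c\,g(t)}{r^3}.
\end{equation}
The function $g$ will be one of our unknowns. Along a solution
of~\eqref{ode}, the \emph{flux} $f=\rho^qc-\rho^{q+1}$ satisfies
\begin{equation}\label{flux}
f_t=\rho^qs\,\big(qc-\alpha_t-(q+1)\rho\big)
=\frac{\rho^{q+1}s^2}r-\frac{\rho^qsc\,g}{r^3}.
\end{equation}

We first produce a solution with $g=0$ that closes up smoothly on
$\{x=0\}$. With $\varepsilon=1/r_0$, a graph $r=r_0+U(x)$ over
$\{|x|\leq\frac12\}$ has $h_0=q+1$ when
\[
\Div\frac{\nabla U}{\sqrt{1+|\nabla U|^2}}
-\frac{\varepsilon}{(1+\varepsilon U)\sqrt{1+|\nabla U|^2}}=q+1 .
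\]
For $\varepsilon=0$ this is solved by $U_0=1-\sqrt{1-|x|^2}$, and the
linearized operator has no term of order zero. For large $r_0$, the
implicit function theorem gives a smooth radial solution $U$ with the
boundary values of $U_0$, and $U\to U_0$ smoothly as $r_0\to\infty$. In
particular, $U$ is strictly convex. We call its graph the \emph{cap}.

The cap has a profile defined for $t\in(-\infty,0]$, with $\rho(0)=\frac12$
and $s,c>0$. It satisfies $|r-r_0|\leq1$ and $r(0)>r_0$. Since
$dt=\sqrt{1+|\nabla U|^2}\,d\rho/\rho$, the ratio $e^t/\rho$ is a smooth
positive function of $x$. So $e^t\omega$ is a smooth coordinate on the
whole cap. In this coordinate, $Y-(r_0,0)$ converges smoothly to a
parametrization of a spherical cap as $r_0\to\infty$. Because $f\to0$ as
$t\to-\infty$, equation~\eqref{flux} gives $f>0$ on $(-\infty,0]$ and
\begin{equation}\label{gain}
f(0)=\int_{-\infty}^0\frac{\rho^{q+1}s^2}{r}\,dt\geq\frac{2\delta}{r_0}.
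\end{equation}

The next lemma shows that the term $g$ cannot use up this flux.

\begin{lemma}[The necks stay open]\label{necks}
Let $r_0$ be large, and let $g\colon\R\to[-\kappa,\kappa]$ be continuous
and zero on $(-\infty,0]$. Then the profile of the cap extends uniquely to
a solution of~\eqref{ode} on $\R$. This solution satisfies $0<\rho<c\leq1$
for all $t$, and
\[
\rho\geq\delta/r_0,\qquad r_t\geq\delta/r_0\qquad\text{for }t\geq0 .
\]
\end{lemma}

\begin{proof}
The equation $\rho_t=\rho s$ keeps $\rho$ positive. As long as $f>0$, we
have $\rho<c\leq1$, so $r$ increases and $\rho^qc\leq\rho c=r_t$.
By~\eqref{flux} and~\eqref{gain},
\[
f(t)\geq f(0)-\kappa\int_0^t\frac{r_t}{r^3}\,dt
\geq\frac{2\delta}{r_0}-\frac{\kappa}{2r_0^2}\geq\frac\delta{r_0}.
\]
Hence $f$ never vanishes. The right-hand sides in~\eqref{ode} stay bounded,
so the solution exists for all $t$. Finally,
$\rho\geq r_t\geq\rho^qc>f$.
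\end{proof}

\begin{remark}
For $g=0$ the lemma gives a properly embedded, rotationally invariant
$\Sph^1\times\R^{n-1}$ of constant mean curvature. This is the hypersurface
that we unwind. The inequality $\rho^q\leq\rho$ in the proof requires
$n\geq3$.
\end{remark}

Along the profiles of Lemma~\ref{necks} we have $0<\sigma<1$,
$|(\log\rho)_t|\leq1$, and
\begin{equation}\label{mu}
\begin{gathered}
\mu=q-(q+1)\sigma-\frac{\sigma s}r+\frac g{r^3},\\
\sigma_t=\sigma s(1+\mu),\qquad r_{tt}=\rho cs(1-\mu).
\end{gathered}
\end{equation}
Therefore, if $\|g\|_{C^{0,1/2}(\R)}\leq\kappa$ and $r_0$ is large, then
\begin{equation}\label{bounds}
\alpha,\ \sigma,\ \mu,\ r_t,\ r_{tt}\ \text{ have norm at most $C$ in }
C^{0,1/2}(\R).
\end{equation}

Besides standard linear elliptic theory~\cite{GT}, we will need the
following classical result~\cite{Ty}.

\begin{proposition}[Schauder--Tychonoff]\label{ST}
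A continuous map from a non-empty compact convex subset of a Fr\'echet
space to itself has a fixed point.
\end{proposition}

\section{The Examples}

We will find the cross-section of $\Sigma_H$ as a small graph over one of
the hypersurfaces $Y$ given by Lemma~\ref{necks}. The error caused by
unwinding splits into its mean over the spheres $\{t=\text{const}\}$ and a
remainder. Outside the cap, the mean is absorbed by $g$, that is, by a
change of profile. This spares us from keeping track of the positions of
the necks. The remainder is absorbed by the graph.

\subsection{The trial cross-sections}

Let $M=\R^{q+1}$, and write its non-zero points as $e^t\omega$. We regard
$Y$ as a map defined on $M$, with the cap corresponding to the closed ball
$\{t\leq0\}$. Fix an $O(q+1)$-invariant metric on $M$ that is the product
metric of $\R\times\Sph^q$ on $\{t\geq-2\}$. Let $\|\cdot\|_k$ be the
supremum, over the unit balls of $M$, of the $C^{k,1/2}$ norm. A function
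$v$ on $M$ is \emph{even} if $v(-p)=v(p)$.

Let $\cB$ be the set of pairs $(v,g)$ such that
\begin{itemize}
\item $v$ is an even function on $M$ with $\|v\|_2\leq\kappa$;
\item $g$ is a function of $t$ that vanishes for $t\leq0$, with
$\|g\|_{C^{0,1/2}(\R)}\leq\kappa$.
\end{itemize}

Fix a smooth function $\chi\colon\R\to[0,1]$ with $\chi=1$ on
$(-\infty,0]$ and $\chi=0$ on $[1,\infty)$, and let $\chi_1(t)=\chi(t+2)$.
Given $(v,g)\in\cB$, take the profile determined by $g$ and define
\[
Z=\big(-\chi_1,(1-\chi_1)\omega\big),\qquad
m=\chi_1+(1-\chi_1)\rho\sigma,\qquad\wh\rho(t)=\rho(\max\{t,0\}).
\]
For $t\geq-1$ we have $Z=(0,\omega)$ and $m=\rho\sigma$. On the cap, $m$
and $\langle Z,N\rangle=\chi_1s+(1-\chi_1)c$ are smooth and at least $1/C$.
Also, $m\geq\rho\sigma$ everywhere. The trial cross-section associated with
$(v,g)$ is
\[
X=Y+r^{-3}v\,Z .
\]
In this and similar formulas, $r$ means the function $r(t)$ of the profile.
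We will also use the linear operator
\[
\cL u=-m\,\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}h_0(Y+\varepsilon uZ),
\]
which depends on $g$ but not on $v$.

\begin{lemma}[Expansion of the mean curvature]\label{expansion}
Let $r_0$ be large and $(v,g)\in\cB$.
\begin{enumerate}
\item The operator $\cL$ commutes with $O(q+1)$ and is uniformly elliptic
on $M$. Its ellipticity constants and the $C^{0,1/2}$ norms of its
coefficients are bounded in terms of $n$. Away from the origin,
\[
\cL u=\frac m{\rho\sigma}\,\Lambda\psi,\qquad
\psi=\frac{\langle Z,N\rangle}{c}\,u,
\]
where
\[
\Lambda\psi=\psi_{tt}+b\,\psi_t+\Delta_{\Sph^q}\psi+q\psi,\qquad
b=s(q-1-2\mu)+\frac{\rho c}r .
\]
\item The map $X$ is an immersion. The function $E$ defined by
\begin{equation}\label{defE}
m\,\big(q+1-h(X)\big)=\rho r^{-3}g+\cL(r^{-3}v)-E
\end{equation}
is even and satisfies $\|r^3E/\wh\rho\,\|_0\leq C_1$.
\end{enumerate}
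\end{lemma}

We postpone the computation to the Appendix. What matters is that $C_1$
does not depend on $\kappa$ or on the size of the necks.

\subsection{The linear problem}

\begin{lemma}\label{linear}
Let $r_0$ be large and fix the profile of a pair in $\cB$. Let $E$ be an
even function with $a:=\|r^3E/\wh\rho\,\|_0<\infty$. Then there are an even
function $v^*$ and a function $g^*(t)$, vanishing for $t\leq0$, such that
\[
\rho r^{-3}g^*+\cL(r^{-3}v^*)=E,\qquad
\|v^*\|_2+\|g^*\|_{C^{0,1/2}(\R)}\leq C_2\,a .
\]
\end{lemma}

\begin{proof}
Write $E=E_0+E_1$, where $E_0$ is the average of $E$ under $O(q+1)$. Then
$\|r^3E_0/\wh\rho\,\|_0\leq a$ and $\|r^3E_1\|_0\leq Ca$. Call a function
\emph{admissible} if it is even and has mean zero on each sphere
$\{t=\text{const}\}$. Thus $E_1$ is admissible, and $\cL$ preserves
admissibility.

We first solve $\cL u_1=E_1$. Suppose that $u$ is an admissible $C^{2,1/2}$
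solution on $\{t\leq T\}$ that vanishes for $t=T$. Define $\psi$ as in
Lemma~\ref{expansion} and set $\eta(t)=\|\psi(t,\cdot)\|_{L^2(\Sph^q)}$.
Only spherical harmonics of degree at least two occur in $\psi$, and on
these $-\Delta_{\Sph^q}\geq2(q+1)$. Wherever $\eta>0$, the Cauchy--Schwarz
inequality gives $\eta\eta_{tt}\geq\int_{\Sph^q}\psi\psi_{tt}$. Since
$|\Lambda\psi|\leq|E_1|$, it follows that
\[
\eta_{tt}+b\eta_t-(q+2)\eta\geq-\|\Lambda\psi\|_{L^2(\Sph^q)}
\geq-Ca\,r^{-3}.
\]
By~\eqref{bounds}, $b$ is bounded and the first two $t$-derivatives of
$r^{-3}$ are $O(r^{-4})$. So, for large $r_0$,
\[
(r^{-3})_{tt}+b\,(r^{-3})_t-(q+2)r^{-3}\leq-r^{-3}.
\]
Consequently $\eta-Ca\,r^{-3}$ has no positive local maximum. An admissible
$C^2$ function vanishes at the origin together with its gradient. Hence
$u=O(\rho^2)$ and $\psi=O(\rho^2/c)=O(\rho)$ as $t\to-\infty$. Since also
$\eta(T)=0$, we conclude that
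\begin{equation}\label{eta}
\eta\leq Ca\,r^{-3}.
\end{equation}

Taking $a=0$, we see that the Dirichlet problem for $\cL$ on $\{t\leq T\}$
is injective on admissible functions. It has index zero on this space,
because the segment from $\cL$ to the Laplacian of $M$ consists of
$O(q+1)$-invariant elliptic operators. So the solution $u$ exists for each
$T$. Since $|u|\leq C|\psi|$, estimate~\eqref{eta} bounds its local $L^2$
norms. Applying interior Schauder estimates and letting $T\to\infty$, we
obtain an admissible function $u_1$ on $M$ with
\[
\cL u_1=E_1,\qquad\|r^3u_1\|_2\leq Ca .
\]
It is the only admissible solution that tends to zero at infinity, by the
same maximum principle.

We next treat $E_0$. Choose $T_0$, depending only on $n$, such that the
ball $\{t\leq-T_0\}$ is small enough for the Dirichlet problem for $\cL$ to
be uniquely solvable there, with uniform estimates. Let $u_0$ solve
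$\cL u_0=E_0$ on this ball with zero boundary values. By uniqueness, $u_0$
depends only on $t$. Continue it to $\{t\leq2\}$ as a solution of the same
equation, which is now a linear ordinary differential equation with bounded
coefficients. The $C^{2,1/2}$ norm of $u_0$ on $\{t\leq2\}$ is at most
$Ca\,r_0^{-3}$. Set
\[
v^*=r^3(u_1+\chi u_0),\qquad
g^*=\frac{r^3}{\wh\rho}\,\big(E_0-\cL(\chi u_0)\big).
\]
Then $g^*$ vanishes for $t\leq0$ and equals $r^3E_0/\wh\rho$ for $t\geq1$.
On $[0,1]$ we have $\wh\rho\geq1/(2e)$. The equation and the estimate in
the lemma follow.
\end{proof}

\section{The proof of Theorem~\ref{main}}

Fix $\kappa=\max\{1,C_1C_2\}$, which depends only on $n$, and let $r_0$ be
large.

\begin{claim}
There is a pair $(v,g)\in\cB$ for which $h(X)=q+1$.
\end{claim}

\begin{proof}
Given $(v,g)\in\cB$, let $E$ be defined by~\eqref{defE}. Let
$\Phi(v,g)=(v^*,g^*)$ be the pair constructed in the proof of
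Lemma~\ref{linear} from $E$ and the profile of $g$. By
Lemmas~\ref{expansion} and~\ref{linear}, $\Phi(\cB)\subset\cB$. The set
$\cB$ is convex, and by the Arzel\`a--Ascoli theorem it is compact in
$C^2_{\rm loc}(M)\times C^0_{\rm loc}(\R)$.

To see that $\Phi$ is continuous, let $(v_j,g_j)\to(v,g)$ in this topology.
By continuous dependence for~\eqref{ode}, the profiles converge in
$C^1_{\rm loc}$. Thus the maps $Y_j$ and $X_j$ converge in $C^2_{\rm loc}$,
and the errors and the coefficients of the operators converge locally
uniformly. The corresponding functions $r^3u_1$ and $u_0$ are bounded in
$C^{2,1/2}$. Any subsequential limits of $u_1$ and $u_0$ solve the problems
that define these functions for $(v,g)$, and those problems have unique
solutions. Hence $\Phi(v_j,g_j)\to\Phi(v,g)$.

By Proposition~\ref{ST}, $\Phi$ has a fixed point. There the right-hand
side of~\eqref{defE} vanishes.
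\end{proof}

Fix such a pair, and put $u=r^{-3}v$, $S=X(M)$ and
$\Sigma=\Pi(S\times\R)$. By Lemma~\ref{necks},
\begin{equation}\label{small}
\|u\|_2\leq Cr_0^{-3},\qquad\text{and}\qquad
\|u\|_2\leq Cr_0^{-2}\rho(t)\quad\text{for all }t\geq-1 .
\end{equation}

\begin{claim}\label{section}
The map $X$ is a proper embedding, and each line parallel to the $x_0$-axis
meets $S$ in at most two points.
\end{claim}

\begin{proof}
On $\{t\leq0\}$, the map $X-(r_0,0)$ is $C^2$-close to a fixed
parametrization of the graph of $U_0$. So $X$ embeds this ball as the graph
of a strictly convex function of $x$ over a convex domain. On
$\{t\geq-1\}$ we have $X=(r(t),(\rho+u)\omega)$, where $r(t)$ increases
strictly to infinity. By~\eqref{small}, each slice
$\omega\mapsto(1+u/\rho)\omega$ is $C^2$-close to the unit sphere, and so
it is embedded and strictly convex.

Points with $t\leq-1$ are mapped into $\{r<r(-\frac12)\}$, and points with
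$t\geq0$ into $\{r>r(-\frac12)\}$. Therefore the preimage of a hyperplane
$\{r=\text{const}\}$ lies entirely in one of the two pieces just described.
The claim follows.
\end{proof}

\begin{claim}\label{embedded}
The hypersurface $\Sigma$ is a properly embedded $H$-plane with
$H=(n-1)/n$, and it satisfies items (1) and (2) of Theorem~\ref{main}.
\end{claim}

\begin{proof}
On $S$ we have $|x|\leq1+Cr_0^{-3}$. For large $r_0$ this gives
\begin{equation}\label{thin}
|(z,y)|\leq\sqrt{1+r^{-2}}\,|x|<\frac n{n-1}<\pi .
\end{equation}
By~\eqref{inj}, $\Pi$ restricts to an injective immersion of $S\times\R$.
This immersion is proper. Indeed, a bound on $(re^{i\theta},z+\theta,y)$
bounds $r$, which confines $(r,x)$ to a compact subset of $S$, and
by~\eqref{thin} it also bounds $\theta$. Hence $\Sigma$ is properly
embedded, complete, and diffeomorphic to $M\times\R=\R^n$. It is of class
$C^{2,1/2}$ and has constant mean curvature $(n-1)/n$, so it is smooth.

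Invariance under screw motions holds by construction. An orbit of the
rotations about $L$ lifts to a line
$\tau\mapsto(r,\theta+\tau,z-\tau,y)$. This line projects bijectively to a
line parallel to the $x_0$-axis, so item (1) follows from
Claim~\ref{section}. The distance from $\Pi(r,\theta,z,y)$ to the point
$(re^{i\theta},\theta,0)$ of the half-helicoid is $|(z,y)|$, so item (2)
follows from~\eqref{thin}.
\end{proof}

\begin{claim}\label{curvature}
The second fundamental form of $\Sigma$ is bounded, and
$\sup_\Sigma|A|\to\infty$ as $r_0\to\infty$.
\end{claim}

\begin{proof}
Let $A_S$ be the second fundamental form of $S$ in the Euclidean metric
$dr^2+|dx|^2$. Near a point with $r=r_*$ and $|x|\leq2$, use the
coordinates $(r,r_*\theta,x)$ on $\wt\Omega$. On a unit ball in these
coordinates, $\Pi$ differs from a Euclidean isometry by $O(1/r_*)$ in
$C^2$. Thus $\frac12|A_S|-1\leq|A|\leq2|A_S|+1$, and it suffices to prove
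the claim for $A_S$.

The map $Y$ is conformal with factor $\rho$ in the coordinates
$(t,\omega)$, and its principal curvatures are $c/\rho$ and $-c\mu/\rho$.
Dilating by $1/\rho(t)$ and using~\eqref{bounds} and~\eqref{small}, we get
\begin{equation}\label{AS}
\rho\,|A_S|=c\sqrt{q+\mu^2}+O(r_0^{-2})\qquad\text{for }t\geq0 .
\end{equation}
Since $\rho\geq\delta/r_0$ there, $A_S$ is bounded.

As $r_0\to\infty$, the functions $(\rho,\alpha)$ converge on compact
intervals to the profile of the unit sphere, for which $\rho\to0$ and
$s\to-1$ as $t\to\infty$. Given $\varepsilon>0$, we can therefore choose
$T>0$ such that $\rho(T)<\varepsilon$ and $s(T)<-\frac12$ for all large
$r_0$. Because $\rho_t=\rho s$ and $\rho\geq\delta/r_0$, there is a first
time $t_1>T$ at which $s=-\frac12$. At that time $\rho<\varepsilon$ and
$c=\sqrt3/2$, so~\eqref{AS} gives $|A_S|\geq1/(2\varepsilon)$.
\end{proof}

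Dilating $\Sigma$ by the factor $(n-1)/(nH)$ gives $\Sigma_H$, and
Theorem~\ref{main} follows from Claims~\ref{embedded}
and~\ref{curvature}.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $\Sigma_H$ is diffeomorphic to $\R^n$, each of its compact subsets
lies in the interior of an $H$-disk in $\Sigma_H$. For item (1), choose
$\Sigma_1$ and $p\in\Sigma_1$ with $|A|(p)>1/\varepsilon$, and apply this
to the closed intrinsic ball of radius $2/\varepsilon$ about $p$.

For item (2), take $H>3/\varepsilon$. By item (2) of the theorem, a
translate of $\Sigma_H$ lies in $\{0<x_{n+1}<3/H\}$ and contains a point
$p$ of the $x_{n+1}$-axis. Then $|p|<\varepsilon$ and
$|A|(p)\geq H>1/\varepsilon$. By properness, the intersection of this
translate with the closed unit ball is compact, so it lies in the interior
of an $H$-disk.
\end{proof}

\section{Appendix: Expansion of the mean curvature}

Here we prove Lemma~\ref{expansion}. The main step is a formula for the
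mean curvature of the hypersurface $(r(t),(\rho+\psi)\omega)$ that is
uniform in $\rho$ and $c$. Let $J$ denote the list consisting of $\psi$ and
its first and second derivatives on $\R\times\Sph^q$, each divided by
$\rho$. Put
\[
\beta_0=\rho c\,\beta(r),\qquad\beta_1=(\rho c)^2\beta'(r).
\]

\begin{claim}\label{formula}
Wherever $J$, $\beta_0$ and $\beta_1$ are small in terms of $n$,
\begin{equation}\label{sigmah}
\sigma h=q-\mu-\frac{\sigma s}r-\frac{\Lambda\psi}\rho+Q .
\end{equation}
Here $Q$ is a finite sum of terms, each of which is a smooth function of
$(\omega,\alpha,\mu,\sigma/r,J,\beta_0,\beta_1)$ multiplied by $\beta_0$,
by $\beta_1$, or by two entries of $J$. These functions depend only on $n$
and are smooth up to $\alpha=\pm\pi/2$. The same formula holds for $h_0$,
with $\beta_0=\beta_1=0$.
\end{claim}

\begin{proof}
Fix $t_*$. In this proof $\rho,c,s,\sigma,\mu$ denote the values at $t_*$.
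Introduce coordinates $(\tau,\xi)$ by $r=r(t_*)+\rho c\,\tau$ and
$x=\rho\xi$, and let $\nabla$ and $\Div$ refer to $\xi$. Then
\[
D=\frac1{\rho c}\,\wh D,\qquad
\wh D=\partial_\tau+\wh\beta(\tau)\,\xi_0\partial_{\xi_0},\qquad
\wh\beta(0)=\beta_0,\quad\wh\beta'(0)=\beta_1 .
\]
Set $\wh W=\rho cW$, so that $\wh W^2=(\wh DF)^2+c^2|\nabla F|^2$.
Differentiation gives
\[
\wh D\Big(\frac{\wh DF}{\wh W}\Big)
=c^2\,\frac{|\nabla F|^2\,\wh D^2F-\frac12\,\wh DF\;\wh D|\nabla F|^2}
{\wh W^3}.
\]
When~\eqref{h} is multiplied by $\sigma=\rho/c$, all negative powers of
$\rho$ and $c$ therefore cancel:
\begin{equation}\label{scaled}
\sigma h=\frac{|\nabla F|^2\,\wh D^2F-\frac12\,\wh DF\;\wh D|\nabla F|^2}
{\wh W^3}+\Div\Big(\frac{\nabla F}{\wh W}\Big)
+\frac\sigma r\,\frac{\wh DF}{\wh W}.
\end{equation}

Take $F=|\xi|-V(\tau,\xi/|\xi|)$, where
$V=(\rho(t)+\psi(t,\omega))/\rho(t_*)$. By~\eqref{mu}, at $\tau=0$ we have
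$dt/d\tau=1$ and $d^2t/d\tau^2=-s(1-\mu)$. Also
$\rho_{tt}=\rho(s^2+c^2\mu)$. Hence, at $\tau=0$,
\[
V=1+\frac\psi\rho,\qquad V_\tau=s+\frac{\psi_t}\rho,\qquad
V_{\tau\tau}=\mu+\frac{\psi_{tt}-s(1-\mu)\psi_t}\rho .
\]
The other derivatives of $V$ of order at most two are entries of $J$. When
$J=0$ and $\beta_0=0$, we have $\wh W^2=s^2+c^2=1$. So the right-hand side
of~\eqref{scaled}, evaluated at $\tau=0$ and $\xi=V\omega$, is a smooth
function of the variables listed in the claim. By Taylor's theorem, it
remains to expand this function to first order in $J$ when
$\beta_0=\beta_1=0$.

In that case, up to terms that are quadratic in $J$,
equation~\eqref{scaled} reads
\[
\sigma h=-\frac{V_{\tau\tau}}{\wh W^3}
+\frac1{\wh W}\Big(\frac qV-\Delta_{\Sph^q}V\Big)
-\frac\sigma r\,\frac{V_\tau}{\wh W},\qquad
\wh W=1+\frac{s\psi_t}\rho .
\]
To first order, the three terms on the right are
\begin{gather*}
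-\mu-\frac{\psi_{tt}-s(1+2\mu)\psi_t}\rho,\qquad
q-\frac{q\psi+\Delta_{\Sph^q}\psi+qs\psi_t}\rho,\\
-\frac\sigma r\Big(s+\frac{c^2\psi_t}\rho\Big).
\end{gather*}
Since $\sigma c^2=\rho c$, their sum is
$q-\mu-\sigma s/r-\Lambda\psi/\rho$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{expansion}]
For $t\geq-1$ we have $Z=(0,\omega)$, $\psi=u$ and $m=\rho\sigma$. So
Claim~\ref{formula} gives $\cL=\Lambda$ there, and the coefficients are
controlled by~\eqref{bounds}. On the cap, $h_0(Y)$ is constant, so the
first variation of $h_0$ depends only on the normal component of the
variation field. The fields $uZ$ and $\psi\,(0,\omega)$ have the same
normal component, which proves the formula for $\cL$ on the punctured cap.
The principal part of $\cL$ on the cap is $m\langle Z,N\rangle$ times the
Laplacian of $Y$. Ellipticity and the bounds on the coefficients there
follow from the smooth convergence of the cap as $r_0\to\infty$. All of the
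data are $O(q+1)$-invariant. This proves item (1).

Now let $u=r^{-3}v$. The map $x\mapsto-x$ preserves $D$, and hence $h$, so
$E$ is even. By~\eqref{bounds}, the $C^{2,1/2}$ norm of $u$ on a unit ball
is at most $C\kappa r^{-3}$, with $r$ evaluated at the center of the ball.

On the cap, $g=0$ and $h_0(Y)=q+1$, and $X$ is a $C^2$-small perturbation
of $Y$. Since $|\beta|+|\beta'|+|\beta''|\leq Cr^{-3}$, the difference
$h(X)-h_0(X)$ has $C^{0,1/2}$ norm at most $Cr_0^{-3}$. Taylor's theorem
for $h_0$ then bounds the $C^{0,1/2}$ norm of $E$ on the cap by
$C(r_0^{-3}+\kappa^2r_0^{-6})$. This is at most $Cr_0^{-3}$ for large
$r_0$.

On $\{t\geq-1\}$, Lemma~\ref{necks} gives $\rho\geq1/(Cr_0)$. Since
$|(\log\rho)_t|\leq1$, the $C^{0,1/2}$ norm of $J$ on a unit ball is at
most $C\kappa r_0r^{-3}\leq C\kappa r_0^{-2}$. Thus $X$ is an immersion and
Claim~\ref{formula} applies with $\psi=u$. Substituting~\eqref{mu}
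into~\eqref{sigmah}, we find
\[
\rho\sigma\,\big(q+1-h(X)\big)=\rho r^{-3}g+\Lambda u-\rho Q ,
\]
so that $E=\rho Q$. By~\eqref{bounds} and the description of $Q$, its
$C^{0,1/2}$ norm on a unit ball is at most
\[
C\big(r^{-3}+\kappa^2r_0^2\,r^{-6}\big)
\leq Cr^{-3}\big(1+\kappa^2/r_0\big).
\]
For $r_0\geq\kappa^2$ this is at most $Cr^{-3}$. Together with the estimate
on the cap, this proves item (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM1} S.~Aryan and A.~D. McWeeney,
\emph{On the Calabi--Yau conjectures for minimal hypersurfaces in higher
dimensions}, arXiv:2602.16048.

\bibitem{AM2} S.~Aryan and A.~D. McWeeney,
\emph{Topological half-space theorems for minimal hypersurfaces in $\R^4$},
arXiv:2607.05755.

\bibitem{AMT} S.~Aryan, A.~D. McWeeney and G.~Tinaglia,
\emph{Calabi--Yau conjecture for minimal hypersurfaces in $\R^4$ with
bounded geometry}, arXiv:2608.04364.

\bibitem{BK} C.~Breiner and N.~Kapouleas,
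\emph{Complete constant mean curvature hypersurfaces in Euclidean space of
dimension four or higher}, Amer. J. Math. \textbf{143} (2021), 1161--1259.

\bibitem{BM} A.~Butscher and R.~Mazzeo,
\emph{CMC hypersurfaces condensing to geodesic segments and rays in
Riemannian manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{11}
(2012), 653--706.

\bibitem{CMT} B.~Coskunuzer, W.~H. Meeks III and G.~Tinaglia,
\emph{Non-properly embedded $H$-planes in $\mathbb H^2\times\R$},
arXiv:1609.08568.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger,
\emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed.,
Springer, 1983.

\bibitem{Hs} W.-Y. Hsiang,
\emph{Generalized rotational hypersurfaces of constant mean curvature in
the Euclidean spaces. I}, J. Differential Geom. \textbf{17} (1982),
337--356.

\bibitem{KKS} N.~Korevaar, R.~Kusner and B.~Solomon,
\emph{The structure of complete embedded surfaces with constant mean
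curvature}, J. Differential Geom. \textbf{30} (1989), 465--503.

\bibitem{MP} R.~Mazzeo and F.~Pacard,
\emph{Constant mean curvature surfaces with Delaunay ends},
Comm. Anal. Geom. \textbf{9} (2001), 169--237.

\bibitem{Me} W.~H. Meeks III,
\emph{The topology and geometry of embedded surfaces of constant mean
curvature}, J. Differential Geom. \textbf{27} (1988), 539--552.

\bibitem{MT1} W.~H. Meeks III and G.~Tinaglia,
\emph{Curvature estimates for constant mean curvature surfaces},
Duke Math. J. \textbf{168} (2019), 3057--3102.

\bibitem{MT2} W.~H. Meeks III and G.~Tinaglia,
\emph{One-sided curvature estimates for $H$-disks},
Camb. J. Math. \textbf{8} (2020), 479--503.

\bibitem{Ni} G.~Niu,
\emph{On do Carmo's question: the properly embedded case},
arXiv:2611.08454.

\bibitem{Ty} A.~Tychonoff,
\emph{Ein Fixpunktsatz}, Math. Ann. \textbf{111} (1935), 767--776.

\end{thebibliography}
\end{document}
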